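\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\C}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Pf}{\mathrm{Pf}}
\newcommand{\Amp}{\mathrm{Amp}}
\newcommand{\On}{\mathrm{O}(n)}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sS}{\mathsf{S}}

\theoremstyle{plain}
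\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Conformally Einstein metrics and conformal invariants]{Obstructions to conformally Einstein metrics and the classification of global conformal invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In any signature and any dimension $n\ge5$, a natural tensor that vanishes for all conformally Einstein metrics has degree greater than $n/2$ in the curvature, modulo the Fefferman--Graham tensor. This bound is sharp. It follows that the Fefferman--Graham tensor is the only obstruction of its weight. It also follows that, up to the Euler characteristic, the total $Q$-curvature is the only conformally invariant action for which Einstein metrics are critical, as conjectured by Boulanger and Rovere. We then show that in every even dimension each scale invariant curvature integral of Einstein metrics has exactly one conformally invariant extension to all metrics. This gives a basis of the global conformal invariants modulo divergences, which was previously known for $n\le 8$. The proof is independent of Alexakis' decomposition theorem and recovers it.
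\end{abstract}

\subjclass[2020]{Primary: 53C18, 53C25; Secondary: 53A55, 53C50}
\keywords{Conformally Einstein metrics, Bach tensor, obstruction tensor, $Q$-curvature, global conformal invariants}

\maketitle
\tableofcontents

\section{Introduction and statement of results}

This paper is about the curvature quantities that conformally Einstein metrics are able to distinguish. A semi-Riemannian metric is {\em conformally Einstein} if near each point it can be rescaled to an Einstein metric. The problem of recognising such metrics from their curvature goes back to Brinkmann \cite{Br}. Extending \cite{KNT}, Gover and Nurowski \cite{GN} showed that for a conformally Einstein metric there is at each point a vector $V$ such that the Cotton tensor $A$ and the Weyl tensor $C$ satisfy
\begin{equation}\label{cspace}
A=C(V,.,.,.),
\end{equation}
and such that the Bach tensor is a fixed multiple of $C(V,.,.,V)$. Francis-Staite and Leistner \cite{FSL} used these conditions to decide which bi-invariant metrics of index at most two are conformally Einstein. For bi-invariant metrics $A=0$, and so the Bach tensor itself has to vanish. For a general metric in dimension greater than four, $V$ must first be eliminated, and this produces expressions of high degree in the curvature. We ask whether there are simpler obstructions.

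Throughout, the dimension is $n\ge 4$ and the signature is arbitrary. A {\em natural tensor} is a finite linear combination of partial contractions of
\[
\nabla^{j_1}R\otimes\dots\otimes\nabla^{j_d}R\otimes g\otimes\dots\otimes g .
\]
Such a term has {\em degree} $d$ and {\em weight} $\sum(j_i+2)$, so the weight counts derivatives of the metric. A natural tensor has {\em degree at least $d$} if it can be written with terms of degree at least $d$. A {\em divergence} is the divergence of a natural vector field.

\begin{definition}
An {\em obstruction} is a natural tensor that vanishes for every conformally Einstein metric of the given dimension and signature.
\end{definition}

In even dimensions there is a distinguished obstruction, which for $n=4$ is the Bach tensor.

\begin{theorem}[Fefferman \& Graham \cite{FG}, Graham \& Hirachi \cite{GH}]\label{fgtheo}
For even $n\ge4$ there is an obstruction $\cO_{ab}$ of weight $n$ that is symmetric, trace-free, divergence-free and conformally covariant. Modulo terms of degree at least two it is a nonzero multiple of $\Delta^{n/2-2}\nabla^c\nabla^dC_{cabd}$. It is a nonzero multiple of the Euler--Lagrange tensor of Branson's $Q$-curvature.
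\end{theorem}

For odd $n$ we put $\cO=0$. Given a natural tensor $L$, let $\langle L\rangle$ denote the natural tensors that can be written with a factor $\nabla^jL$ in every term. All elements of $\langle\cO\rangle$ are obstructions. In Section~\ref{obssec} we show that in low degree there are no others, however many derivatives are allowed.

\begin{theorem}\label{obstheo}
Let $n\ge5$ and $l=\lfloor n/2\rfloor$. Let $T$ be an obstruction, or merely a natural tensor that vanishes for all conformally Ricci-flat metrics. Then:
\begin{enumerate}
\item $T$ is the sum of an element of $\langle\cO\rangle$ and a natural tensor of degree at least $l+1$.
\item If $T$ has weight at most $2l+2$, then $T\in\langle\cO\rangle$.
\end{enumerate}
Both bounds are sharp: there is an obstruction of degree $l+1$ and weight $2l+3$ that is not in $\langle\cO\rangle$.
\end{theorem}

In particular there is no nonzero obstruction of weight less than $n$, so no formula of bounded weight gives an obstruction in all dimensions.

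Now let $n$ be even. A natural scalar $I$ of weight $n$ is a {\em global conformal invariant} if $\int I\,\mathrm{dvol}$ is unchanged by compactly supported conformal changes, that is, if its Euler--Lagrange tensor $E(I)$ is trace-free. Examples are the Pfaffian $\Pf$ of the curvature, the $Q$-curvature, divergences, and pointwise conformal invariants.

\begin{corollary}\label{uniquecor}
Let $n\ge 4$ be even.
\begin{enumerate}
\item Every obstruction of weight $n$ with two indices is a constant multiple of $\cO$.
\item If $I$ is a global conformal invariant and $E(I)$ vanishes for all Ricci-flat metrics, then $I$ is a linear combination of $Q$, $\Pf$ and a divergence.
\end{enumerate}
\end{corollary}

Graham and Hirachi \cite[Theorem 1.2]{GH} proved the uniqueness of $\cO$ among conformally covariant tensors modulo terms of degree at least two. The uniqueness of the conformally invariant action for which Einstein metrics are critical was found by explicit computation for $n=6$ in \cite{LPP} and for $n=8$ in \cite{BR}. Corollary~\ref{uniquecor} proves the conjecture of Boulanger and Rovere \cite{BR} that both the tensor and the action are unique in all even dimensions.

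Next we turn to the space $\cG_n$ of all global conformal invariants modulo divergences. By the theorem of Alexakis \cite{Al}, known as the Deser--Schwimmer conjecture, $\cG_n$ is spanned by $\Pf$ and the pointwise conformal invariants; see \cite{BFL} for a cohomological approach. This does not determine $\cG_n$, because for $n\ge8$ some pointwise invariants are divergences \cite{CKLTY}. To our knowledge a basis, and even the dimension, is known only for $n\le8$ \cite{BE,CL}.

We show that $\cG_n$ is described completely by Einstein metrics. Let $\cE_n$ be the space of natural scalars of weight $n$ restricted to Einstein metrics, modulo divergences. Let $\cA_k$ be the space of natural scalars of weight $k$ restricted to Ricci-flat metrics, modulo divergences, and put $a_k=\dim\cA_k$. We will see that $a_k$ depends neither on the signature nor on $n$, as long as $n\ge k$. If $I$ is a linear combination of complete contractions of weight at most $n$, we write $\widetilde I$ for the pointwise conformal invariant obtained by evaluating the same expression on the ambient metric \cite[Chapter 9]{FG}. In Section~\ref{globalsec} we prove:

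\begin{theorem}\label{globaltheo}
Let $n\ge4$ be even. Then restriction to Einstein metrics is an isomorphism $\cG_n\to\cE_n$. If $I_{k,1},\dots,I_{k,a_k}$ represent a basis of $\cA_k$, then
\begin{equation}\label{basis}
\Pf\qquad\text{and}\qquad \big(\Delta^{(n-k)/2}I_{k,i}\big)^{\sim},\quad k=4,6,\dots,n,\quad 1\le i\le a_k,
\end{equation}
represent a basis of $\cG_n$. In particular,
\[
\dim\cG_n=1+a_4+a_6+\dots+a_n .
\]
\end{theorem}

The values $a_4=1$, $a_6=2$ and $a_8=7$ give $\dim\cG_n=2,4,11$ for $n=4,6,8$, in agreement with the computation in \cite{CL}. The proof uses neither Alexakis' theorem nor the classification of pointwise conformal invariants, and the former is a consequence of \eqref{basis}.

Both theorems rest on one formula for the action of special conformal transformations on symbols, Lemma~\ref{wardlemma}. The operator in it is familiar from conformal Ward identities in momentum space \cite{BMS}. We exploit that in degree at most $n/2$ the momenta and polarisations are generically independent, so that the Ward identity splits into simple recursions. Invariants of the form \eqref{basis}, and their evaluation on Einstein metrics, are taken from Case, Khaitan, Lin, Tyrrell and Yuan \cite{CKLTY}. Einstein metrics were used to read off conformal anomalies in low dimensions in \cite{BD}. Section~\ref{divsec} is an algebraic version of the descent method of \cite{BBH}, and the exceptional role that Lovelock terms play there is known from the study of graviton amplitudes \cite{CGG}.

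\section{Natural tensors and their symbols}\label{symbolsec}

\subsection{Conventions and classical results}
Let $\eta$ be the flat metric of the given signature on $\rr^n$. A dot denotes its complex bilinear extension to $\V=\C^n$, and $\On$ is the complex orthogonal group. As all our statements are linear, we may allow complex coefficients in natural tensors. We write the Einstein equation as $\Ric=2(n-1)\lambda g$.

Natural tensors are the same as equivariant polynomials in the Taylor coefficients of the metric in normal coordinates \cite{Ep,We}. Hence an identity between natural tensors that holds in one signature holds in all. We will use the following known results.

\begin{theorem}\label{classical}\
\begin{enumerate}
\item For $N\ge2$, the $N$-jets at $0$ of germs of Einstein metrics form a submanifold of the jet space, on which $\lambda$ is a submersion. The tangent space to $\{\lambda=0\}$ at the jet of $\eta$ consists of the jets of solutions of the linearised equation $\Ric'(h)=0$.
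\item If $n$ is even and $I$ is a natural scalar of weight $n$ with $E(I)=0$, then $I$ is a multiple of $\Pf$ plus a divergence.
\item A symmetric divergence-free natural $2$-tensor that involves no derivatives of the curvature is a linear combination of tensors of weight less than $n$.
\end{enumerate}
\end{theorem}

Part (1) is the formal integrability of the Einstein equation \cite{Ga,Kr}, combined with the Cartan--K\"ahler theorem. Part (2) is due to Gilkey \cite{Gi}, and part (3) to Lovelock \cite{Lo}.

\subsection{Symbols}
A {\em perturbation} is a formal power series $h$ at $0\in\rr^n$ with values in $S^2\V$. Let $\cD$ be the space of linear forms on perturbations that involve only finitely many coefficients. We identify $S\in\cD$ with the polynomial
\[
S(p,e)=S\big(\exp(p\cdot x)\,e\otimes e\big),\qquad p,e\in\V,
\]
which is homogeneous of degree two in $e$. Thus $\cD^{\otimes d}$ consists of the polynomials in $p_1,e_1,\dots,p_d,e_d$ that are quadratic in each $e_i$. We put
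\[
s=p\cdot p,\qquad t=p\cdot e,\qquad u=e\cdot e,\qquad G=p\cdot\partial_e ,
\]
and attach an index $i$ when these refer to $(p_i,e_i)$. In the presence of several pairs, $(s)$ is the ideal generated by all $s_i$, and similarly for $(t,u)$ and $(s,t,u)$.

The group $\mathrm{GL}_2\C$ acts on $\C[p,e]$, commuting with $\On$, and $G$ is its raising operator. The kernel of $G$ is the algebra generated by the components of $p$ and $p\wedge e$. The linearised curvature corresponds to a multiple of $(p\wedge e)^{\otimes2}$. Hence $\cR=\cD\cap\ker G$ is spanned by the derivatives of the linearised curvature.

Let $\cZ$ be the space of trivial perturbations $\mathcal L_\xi\eta+f\eta$, and let $\cW\subset\cR$ be its annihilator.

If $T$ is a natural tensor with $r$ indices and of degree at least $d$, then
\[
T(\eta+\epsilon h)(0)=\epsilon^d\,T_d(h,\dots,h)+O(\epsilon^{d+1}),\qquad T_d\in(S^d\cR\otimes\V^{\otimes r})^{\On}.
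\]
We call $T_d$ the {\em symbol} of $T$. Its total degree in the $p_i$ is the weight. Normal coordinates, complete reducibility and Weyl's first fundamental theorem give the following standard facts.
\begin{enumerate}
\item[(S1)] Every invariant element of $S^d\cR\otimes\V^{\otimes r}$ is a symbol, and $T_d=0$ if and only if $T$ has degree at least $d+1$.
\item[(S2)] Let $L$ be $\Ric$ or $\cO$, and let $\cR_L\subset\cR$ be the $\C[p]$-module generated by the components of its linearisation $L'$. Then every invariant element of $(\cR_L\cdot S^{d-1}\cR)\otimes\V^{\otimes r}$ is the symbol of an element of $\langle L\rangle$.
\end{enumerate}
By linear algebra in each homogeneous component, $\cR_L$ is the annihilator of $\ker L'$. So (S2) applies exactly to the symbols that vanish on $(\ker L')^d$.

\begin{lemma}\label{conelemma}
Let $Y=\{s=t=u=0\}\subset\V^2$.
\begin{enumerate}
\item The polynomials $s,t,u$ form a regular sequence, and $(s,t,u)$ is the vanishing ideal of $Y^d$ for every $d$.
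\item If $d=1$, or if $n\ge5$ and $2d\le n$, then the points whose $2d$ vectors are linearly independent are dense in $Y^d$.
\item If $p\cdot p\ne0$, then $S^2\V$ is spanned by $\eta$, the tensors $p\otimes v+v\otimes p$, and the tensors $e\otimes e$ with $t=u=0$. In particular $\cW\cap(t,u)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Witt's theorem the independent pairs in $Y$ form one $\On$-orbit. It has dimension $2n-3$, and $\mathrm ds,\mathrm dt,\mathrm du$ are independent along it. The dependent pairs form a set of dimension $n<2n-3$. So $Y$ is a generically reduced complete intersection. It is therefore reduced, as is $Y^d$, and the orbit is dense in $Y$.

For $n\ge5$ the stabiliser of an independent pair contains a reflection, so $Y$ and $Y^d$ are irreducible. For (2) it then suffices to give one point when $d\ge2$. Take vectors with $v_i\cdot v_j=w_i\cdot w_j=0$ and $v_i\cdot w_j=\delta_{ij}$, and put
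\begin{equation}\label{point}
p_i=v_i,\qquad e_i=w_{i+1},\qquad i\in\mathbb Z/d .
\end{equation}
Part (3) holds because the squares of null vectors span the trace-free symmetric tensors on $p^\perp$.
\end{proof}

\subsection{Ricci-flat metrics}
Let $F=\C[p,e]/(s,t,u)$, let $F_j$ be its part of degree $j$ in $e$, and let $\cH$ be the kernel of $G:F_2\to F_1$.

\begin{proposition}\label{ricprop}
A natural tensor that vanishes for all Ricci-flat metrics lies in $\langle\Ric\rangle$. If the restrictions to Ricci-flat metrics of natural tensors with $r$ indices are filtered by degree, then the symbol identifies the $d$-th graded piece with $(S^d\cH\otimes\V^{\otimes r})^{\On}$.
\end{proposition}

\begin{proof}
Taking highest weight vectors for $\mathrm{GL}_2\C$ is an exact functor. So $\cR\to\cH$ is onto, and its kernel is the image of the highest weight vectors of degree two in $e$ in $\mathrm{span}(s,t,u)\otimes\C[p,e]$. Since $Gs=0$, $Gt=s$ and $Gu=2t$, this kernel consists of the elements
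\[
sf-t\,Gf+\tfrac12u\,G^2f,\qquad f\in\cD .
\]
For $f=e_ae_b$ this is $-2\Ric'_{ab}$. Hence $\cH=\cR/\cR_{\Ric}$.

If $T$ has degree at least $d$ and vanishes for Ricci-flat metrics, then $T_d$ vanishes on $(\ker\Ric')^d$ by Theorem~\ref{classical}(1) and polarisation. That is, its image in $S^d\cH\otimes\V^{\otimes r}$ is zero. Conversely, if this image is zero, then by (S1) and (S2) the tensor $T$ has degree at least $d+1$ modulo $\langle\Ric\rangle$. Both claims follow, because the degree is bounded by half the weight.
\end{proof}

\subsection{Special conformal transformations}
Let $\Gamma$ be the group of germs at $0$ of the flows of the vector fields
\[
\xi_b=2(b\cdot x)x-(x\cdot x)b,\qquad b\in\rr^n.
\]
If $\phi\in\Gamma$ and $\phi^*\eta=\omega\eta$, we put $\phi\cdot h=\omega^{-1}\phi^*h$. This action preserves $\cZ$, and its generator is $\kappa_bh=\mathcal L_{\xi_b}h-4(b\cdot x)h$. On $\exp(p\cdot x)\,e\otimes e$ the generator acts as
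\[
2(b\cdot x)(p\cdot x)+2(e\cdot x)\,b\cdot\partial_e-(b\cdot p)(x\cdot x)-2(b\cdot e)\,x\cdot\partial_e .
\]
Its transpose on $\cD$ is therefore
\[
K_b=2p^ab^c\,\partial_{p^a}\partial_{p^c}+2e^ab^c\,\partial_{p^a}\partial_{e^c}-(b\cdot p)\,\partial_p\cdot\partial_p-2(b\cdot e)\,\partial_p\cdot\partial_e .
\]
This is linear in $b$, so we allow $b\in\V$. On polynomials in $d$ pairs, $K_b$ denotes the sum of these operators over all pairs. For a multi-index $\alpha$ we write $s^\alpha=\prod s_i^{\alpha_i}$, and $1_i$ is the $i$-th unit multi-index. Finally, let
\[
c(m)=2m(2m-n).
\]

\begin{lemma}\label{wardlemma}
Let $\mathfrak b$ be the ideal generated by all $t_i$, $u_i$ and $b\cdot e_i$. Then $K_b$ maps $(t,u)$ into $\mathfrak b$, and for every polynomial $f$,
\[
K_b(s^\alpha f)\equiv\sum_i c(\alpha_i)\,(b\cdot p_i)\,s^{\alpha-1_i}f\quad\text{modulo }(s^\alpha)+\mathfrak b .
\]
For $\On$-invariant polynomials, the same holds within the ring of invariant polynomials in $b$ and the $p_i,e_i$.
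\end{lemma}

\begin{proof}
It suffices to consider one pair. The Leibniz rule gives
\begin{align*}
[K_b,s]&=(4-2n)\,b\cdot p+4s\;b\cdot\partial_p+4t\;b\cdot\partial_e-4(b\cdot e)\,G,\\
[K_b,t]&=2t\;b\cdot\partial_p+2u\;b\cdot\partial_e+2(b\cdot e)(1-n-e\cdot\partial_e),\\
[K_b,u]&=0 .
\end{align*}
The last two lines prove the first claim. The congruence follows from the first line by induction, since $c(m)-c(m-1)=4-2n+8(m-1)$. Every term in these formulae is invariant, which gives the last claim.
\end{proof}

\section{Obstructions of low degree}\label{obssec}

Let $\cX$ be the space of perturbations $h+f\eta$ with $\Ric'(h)=0$, and let $\cB=\ker\cO'$. Both contain $\cZ$. For odd $n$ every perturbation lies in $\cB$. The following is the linear version of Theorem~\ref{obstheo}.

\begin{proposition}\label{keyprop}
Assume that $d\le1$, or that $n\ge5$ and $2d\le n$. If $S\in\cD^{\otimes d}$ vanishes on $(\phi\cdot\cX)^d$ for every $\phi\in\Gamma$, then $S$ vanishes on $\cB^d$.
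\end{proposition}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. Inserting an element of $\cZ$ into one slot of $S$ gives an element of $\cD^{\otimes(d-1)}$ that satisfies the hypothesis. So $S$ vanishes on $\cB^d$ whenever one argument is in $\cZ$. Let $\pi$ be a projection of the space of perturbations that respects homogeneous components and has kernel $\cZ$. It preserves every subspace containing $\cZ$. Hence $S\circ(\pi,\dots,\pi)$ satisfies the hypothesis and agrees with $S$ on $\cB^d$. We may therefore assume $S\in\cW^{\otimes d}$.

Let $\cJ$ be the space of all elements of $\cW^{\otimes d}$ that satisfy the hypothesis. It is invariant under $\Gamma$, and hence under every $K_b$. Let $\fq=(t,u)$ for odd $n$, and $\fq=(t,u,s_1^{n/2},\dots,s_d^{n/2})$ for even $n$. As $c(n/2)=0$, Lemma~\ref{wardlemma} gives $K_b\fq\subset\fq+\mathfrak b$. We claim that
\begin{equation}\label{claim}
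\cJ\subset\fq+(s)^m\qquad\text{for all }m\ge1 .
\end{equation}
For $(p,e)\in Y$ the perturbation $\exp(p\cdot x)\,e\otimes e$ lies in $\cX$. So the case $m=1$ follows from Lemma~\ref{conelemma}(1).

Assume \eqref{claim} for some $m$, and write $S\in\cJ$ as
\[
S\equiv\sum_{|\alpha|=m}s^\alpha f_\alpha\quad\text{modulo }\fq ,
\]
where for even $n$ only multi-indices with all $\alpha_j<n/2$ occur. Let $y=(k_j,e_j)_j\in Y^d$ have linearly independent vectors, and fix $i$. Choose $b$ with
\[
b\cdot e_j=0,\qquad b\cdot k_j=\delta_{ij}\qquad\text{for all }j.
\]
Choose also null vectors $q_j$ with $q_j\cdot e_j=0$ and $q_j\cdot k_j=\frac12$, and substitute $p_j=k_j+\tau_jq_j$. Then $s_j=\tau_j$ and $\mathfrak b$ becomes zero.

By the induction hypothesis $K_bS\in\fq+(s)^m$. We apply Lemma~\ref{wardlemma} and compare the terms of degree $m-1$ in $\tau$, ignoring multiples of the $\tau_j^{n/2}$ when $n$ is even. This gives
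\[
\sum_\alpha c(\alpha_i)\,f_\alpha(y)\,\tau^{\alpha-1_i}=0 .
\]
Here $c(\alpha_i)\neq0$ whenever $\alpha_i>0$. Since $i$ was arbitrary and $m\ge1$, all $f_\alpha$ vanish at $y$. By Lemma~\ref{conelemma} they lie in $(s,t,u)$. This proves \eqref{claim}, and as $\fq$ is homogeneous, we get $\cJ\subset\fq$.

Let $\fq_1$ be the ideal $\fq$ for a single pair. The map $\cW/(\cW\cap\fq_1)\to\C[p,e]/\fq_1$ is injective, and so is its $d$-th tensor power. Hence $S$ is a sum of tensor products, each with a factor in $\cW\cap\fq_1$. It remains to see that $\cW\cap\fq_1$ annihilates $\cB$. For odd $n$ this space is zero by Lemma~\ref{conelemma}(3). For even $n$, Theorem~\ref{fgtheo} shows that $\cO'_{ab}\in\cW$ and, after rescaling $\cO$, that
\begin{equation}\label{osymbol}
\cO'_{ab}\equiv s^{n/2}e_ae_b\quad\text{modulo }(t,u).
\end{equation}
An element of $\cW\cap\fq_1$ is congruent to some $s^{n/2}f^{ab}(p)e_ae_b$ modulo $(t,u)$. By Lemma~\ref{conelemma}(3) it is equal to $f^{ab}(p)\cO'_{ab}$, which annihilates $\cB$.
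\end{proof}

The obstruction that shows sharpness is obtained by eliminating $V$ from \eqref{cspace} with a wedge product.

\begin{example}\label{sharpex}
Let $n\ge5$ and $l=\lfloor n/2\rfloor$. On $\rr\oplus TM$, with $\theta$ the projection onto $\rr$, consider the $2$-forms
\[
\Omega_{X,X'}=C(.,.,X,X')+\theta\wedge A(.,X,X'),\qquad X,X'\in TM .
\]
Take $l+1$ of them, $\Omega_0,\dots,\Omega_l$, and a vector $Z\in TM$, and form
\[
\Omega_0\wedge\Omega_1\wedge\dots\wedge\Omega_l\quad(n\text{ odd}),\qquad
(\iota_Z\Omega_0)\wedge\Omega_1\wedge\dots\wedge\Omega_l\quad(n\text{ even}).
\]
This is a form of top degree $n+1$. It equals $\theta\wedge T$, where $T$, as a function of all the vectors involved, is a natural tensor of degree $l+1$ and weight $2l+3$. If \eqref{cspace} holds, then every factor is annihilated by $(-1,V)$, and the product vanishes. So $T$ is an obstruction.

The tensors $C$ and $A$ at a point can be prescribed freely by a $3$-jet of a metric. Let $X_1,\dots,X_n$ be an orthonormal basis. Let $C$ be diagonal in the basis $X_i\wedge X_j$ with nonzero eigenvalues, which is possible for $n\ge4$, and let $A(X_n,X_1,X_2)\ne0$. With $\Omega_j=\Omega_{X_{2j-1},X_{2j}}$, $\Omega_0=\Omega_1$ and $Z=X_n$, the product is a nonzero multiple of $A(X_n,X_1,X_2)$ times a volume form. Hence $T\ne0$.

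To see that $T\notin\langle\cO\rangle$ for even $n$, we extend this $3$-jet, with $g(0)=\eta$, to a formal solution of $\cO=0$. Suppose that $\cO(g)$ begins with a homogeneous polynomial $U$ of degree $j$. Then $U$ is trace-free and divergence-free for $\eta$, so it is annihilated by $\cD\cap(t,u)$. By \eqref{osymbol} and Lemma~\ref{conelemma}(1), every relation $f^{ab}(p)\cO'_{ab}=0$ has $f^{ab}e_ae_b\in(t,u)$. By duality $U=-\cO'(h)$ for some $h$ that is homogeneous of degree $n+j$. Then $\cO(g+h)$ vanishes to higher order, and we iterate. At the resulting formal solution all elements of $\langle\cO\rangle$ vanish, while $T$ does not.
\end{example}

\begin{proof}[{\bf Proof of Theorem~\ref{obstheo}}]
Using constant rescalings of the metric, we may assume that $T$ has a single weight. Suppose that $T$ has degree at least $d$, where $d\le l$. By Theorem~\ref{classical}(1), each finite jet of a real element of $\phi\cdot\cX$ is tangent at $\eta$ to a curve of jets of metrics
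\[
\omega^{-1}\phi^*\big((1+\epsilon f)g_\epsilon\big),\qquad \Ric(g_\epsilon)=0 .
\]
These are conformally Ricci-flat. So the components of $T_d$ vanish on $(\phi\cdot\cX)^d$, and by Proposition~\ref{keyprop} they vanish on $\cB^d$. By (S2) and (S1) we can raise the degree of $T$ by subtracting an element of $\langle\cO\rangle$ of the same weight. The difference still vanishes for conformally Ricci-flat metrics, and (1) follows by iteration.

For (2) we may now assume that $T$ has degree at least $l+1$. Then $T=0$ unless its weight is $2l+2$. In that case $T_{l+1}$ involves only the quadratic terms of its arguments. But $\cX$ contains every quadratic perturbation, because $\Ric'(f\eta)$ takes all constant values for quadratic $f$. Hence $T_{l+1}=0$ and $T=0$.

Sharpness is Example~\ref{sharpex}. Note that a tensor of weight $2l+3$ has no terms of degree greater than $l+1$.
\end{proof}

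\begin{proof}[{\bf Proof of Corollary~\ref{uniquecor}}]
Let $T$ be a natural $2$-tensor of weight $n$ that vanishes for conformally Ricci-flat metrics. Then $T\in\langle\cO\rangle$. For $n\ge6$ this is Theorem~\ref{obstheo}, and for $n=4$ the same proof applies with $l$ replaced by $1$. Since $\cO$ already has weight $n$, the tensor $T$ is the image of $\cO$ under an equivariant linear map from trace-free symmetric tensors to $2$-tensors. So it is a multiple of $\cO$, which proves (1).

In (2) the tensor $E(I)$ is conformally covariant, so it vanishes for conformally Ricci-flat metrics and is a multiple of $\cO$. By Theorem~\ref{fgtheo} there is a constant $a$ with $E(I-aQ)=0$. Now apply Theorem~\ref{classical}(2).
\end{proof}

\begin{remark}
For $n=4$ the variety $Y$ has two components, and Lemma~\ref{conelemma}(2) fails for $d=2$. Accordingly there is a further quadratic obstruction in this dimension, the Eastwood--Dighton tensor \cite{BM}.
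\end{remark}

\section{Divergences on Ricci-flat manifolds}\label{divsec}

In this section we compute $\cA_k$ in terms of symbols. Throughout, $2d\le n$ and $P=p_1+\dots+p_d$.

Let $\sS$ be the ring of $\On$-invariant polynomials in $2d$ vectors. By the two fundamental theorems of invariant theory \cite{We}, it is the polynomial ring in their scalar products. The equivariant polynomial maps to $\Lambda^q\V$ are generated over $\sS$ by the wedge products of $q$ of the vectors. These generators are free, because $2d$ generic vectors are independent.

Let $M=M_1\otimes\dots\otimes M_d$ be a tensor product of $\On$-equivariant graded $\C[p]$-modules. Let $H_q(M)$ be the homology of the complex
\[
\sK_q(M)=(M\otimes\Lambda^q\V)^{\On},
\]
whose differential is contraction with $P$. By Proposition~\ref{ricprop}, the part of $\sK(\cH^{\otimes d})$ that is invariant under the symmetric group $\fS_d$ is the $d$-th graded piece of the complex of natural forms on Ricci-flat manifolds, with the divergence as differential.

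The cokernel of $G$ on a $\mathrm{GL}_2\C$-module is represented by the lowest weight vectors. In $F_1$ these are the components of $e$ and of $p\wedge e$. So there is an exact sequence of $\C[p]$-modules
\begin{equation}\label{resolution}
0\longrightarrow\cH\longrightarrow F_2\stackrel{G}{\longrightarrow}F_1\longrightarrow\fe\longrightarrow0,
\end{equation}
where $\fe$ has a submodule $\Lambda^2\V$ with quotient $\V$, and $p$ acts as zero on both.

\begin{lemma}\label{koszullemma}
Let $M$ have $r\ge1$ factors from $\{F_1,F_2\}$ and $d-r$ factors $\fe$. Then $H_q(M)=0$ for $q>0$ if $r\ge3$, for $q>1$ if $r=2$, and for $q>2$ if $r=1$.
\end{lemma}

\begin{proof}
By the long exact sequence we may replace each $\fe$ by $\V$ or $\Lambda^2\V$. These are direct summands of the polynomial ring in two auxiliary vectors, on which $p$ acts as zero. So it suffices to treat $M=F^{\otimes r}\otimes\C[z_1,\dots,z_{2d-2r}]$ with $P=p_1+\dots+p_r$.

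Then $\sK(M)$ is the Koszul complex of the $2d$ linear forms $P\cdot p_i$, $P\cdot e_i$ and $P\cdot z_j$, in the polynomial ring on all scalar products other than $s_i,t_i,u_i$. Its homology vanishes above the dimension of the space of linear relations between these forms.

The forms $P\cdot z_j$ and $P\cdot e_i$ involve mutually disjoint sets of variables, which do not occur in the forms $P\cdot p_i$. They are nonzero, except for $P\cdot e_1$ when $r=1$. Moreover, $\sum\gamma_i\,P\cdot p_i=0$ holds if and only if $\gamma_i+\gamma_j=0$ for all $i\ne j$. So the space of relations has dimension $0$, $1$ and $2$ in the three cases.
\end{proof}

Let $\fp\subset\sS$ be the ideal generated by all $P\cdot p_i$ and $P\cdot e_i$. Averaging over $\On$ shows that it consists of the invariants that vanish on $\{P=0\}$. Put
\[
\sQ=\sS/\big(\fp+(s,t,u)\big)=H_0(F^{\otimes d}).
\]
Each $G_i$ acts on $\sQ$ as a derivation. Let $\Amp_d$ be the space of $\fS_d$-invariant elements of $\sQ$ that are quadratic in each $e_i$, have degree at most $n$ in the $p_i$, and are annihilated by all $G_i$. (Physicists call these contact amplitudes of $d$ gravitons.) Let $h_d$ be the dimension of the part of $H_0(\cH^{\otimes d})^{\fS_d}$ of degree at most $n$ in the $p_i$.

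\begin{proposition}\label{homprop}
For $1\le d\le n/2$ we have $H_1(\cH^{\otimes d})^{\fS_d}=0$. In this range, $h_1=0$, $h_2=1$, $h_3\ge2$, and $h_d\ge\dim\Amp_d$ for $d\ge4$.
\end{proposition}

\begin{proof}
For $d=1$ the complex is zero. For $d\ge2$, let $D$ be the Gram determinant of the $2d$ vectors. It defines a symmetric element of $\sK_0(\cH^{\otimes d})$, which is nonzero at the point \eqref{point}. It is not a boundary, since its degree $2d$ in the $p_i$ is the lowest that occurs in $\cH^{\otimes d}$. On the other hand, adding up the rows that belong to the $p_i$ shows that $D\in\fp$. So $D$ is a nonzero element of the kernel of the natural map
\[
\varepsilon:H_0(\cH^{\otimes d})\longrightarrow H_0(F_2^{\otimes d})\subset\sQ .
\]

Let $d=2$, and let $U_i$ be the formal span of $p_i$ and $e_i$. By Cauchy's formula,
\[
\sS/(s,t,u)=\mathrm{Sym}(U_1\otimes U_2)=\bigoplus_\mu S_\mu U_1\otimes S_\mu U_2 ,
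\]
where $\mu$ runs over the partitions with at most two parts. The spaces $\sK_0$ and $\sK_1$ consist of the highest weight vectors, in this ring and in its tensor product with $U_1\oplus U_2$, for which both partitions have second part $2$. Put $z=p_1\cdot p_2$. By Pieri's rule, $\sK_0$ is spanned by the $z^jD$, and $\sK_1$ by the $z^jD\,p_1$ and $z^jD\,p_2$. So the symmetric part of $\sK_1$ is spanned by the $z^jD\,P$, whose boundaries are $2z^{j+1}D$. This proves the claims for $d=2$.

Let $d\ge3$, and let $N$ be the complex $F_2\to F_1\to\fe$, placed in degrees $0,1,2$. By \eqref{resolution}, $N^{\otimes d}$ is a resolution of $\cH^{\otimes d}$. We obtain an $\fS_d$-equivariant spectral sequence
\[
E^1_{q,j}=H_q\big((N^{\otimes d})^j\big)\ \Longrightarrow\ H_{q-j}(\cH^{\otimes d}).
\]
A summand with $d-r$ factors $\fe$ has $j\ge2(d-r)$. By Lemma~\ref{koszullemma}, a nonzero term with $q>0$ is of one of three kinds:
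\begin{enumerate}[(i)]
\item $r=2$, and then $q-j\le5-2d$;
\item $r=1$, and then $q-j\le4-2d$;
\item $r=0$, and then $j=2d$ and $q\le2d$, because tensors in $\fe^{\otimes d}$ have at most $2d$ indices.
\end{enumerate}
There is no term with $q-j>0$, so $H_1(\cH^{\otimes d})=0$.

The space $E^2_{0,0}$ is the common kernel of the $G_i$ in $H_0(F_2^{\otimes d})$, and $E^\infty_{0,0}$ is the image of $\varepsilon$. The higher differentials from position $(0,0)$ land in terms with $q>0$ and $q-j=-1$. For $d\ge4$ the only such term is a subquotient of $\sK_{2d-1}(\fe^{\otimes d})$. An invariant in this space has one factor in $\V$ and all others in $\Lambda^2\V$. So the space is a sum of $d$ lines that are permuted transitively by $\fS_d$, and its $\fS_d$-invariant part has dimension at most one. Hence the map to $\Amp_d$ induced by $\varepsilon$ has a cokernel of dimension at most one. Its kernel contains $D$, and therefore $h_d\ge\dim\Amp_d$.

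For $d=3$, all $p_i\cdot p_j$ vanish in $\sQ$, which is the polynomial ring in
\begin{equation}\label{xy}
x_i=e_{i+1}\cdot e_{i+2},\qquad y_i=e_i\cdot p_{i+1},\qquad i\in\mathbb Z/3 .
\end{equation}
The square of the trace of the product of the three endomorphisms $p_i\wedge e_i$ is a symmetric element of $\sK_0(\cH^{\otimes3})$. It is mapped by $\varepsilon$ to a nonzero multiple of $(y_1y_2y_3)^2$. So its class is independent of that of $D$, and $h_3\ge2$.
\end{proof}

\begin{corollary}\label{divcor}
Let $n$ be even.
\begin{enumerate}
\item If a natural vector field $X$ of weight less than $n$ is divergence-free for all Ricci-flat metrics, then there is a natural $2$-form $Z$ such that $X^a-\nabla_bZ^{ab}\in\langle\Ric\rangle$.
\item For $k\le n$, the number $a_k$ is independent of $n$ and of the signature. Moreover, $a_2=0$ and $a_4+a_6+\dots+a_n=h_2+\dots+h_{n/2}$.
\end{enumerate}
\end{corollary}

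\begin{proof}
Fix $k\le n$, and consider the complex of natural $q$-forms of weight $k-q$ restricted to Ricci-flat metrics. Its filtration by degree involves only $d\le n/2$, so $H_1$ vanishes for every graded piece. By the long exact sequences, $H_1$ of the whole complex vanishes. With Proposition~\ref{ricprop} this gives (1).

For the same reason, $a_k$ is the sum over $d$ of the dimensions of the parts of $H_0(\cH^{\otimes d})^{\fS_d}$ of degree $k$. These vanish for odd $k$, since $-1\in\On$, and for $k<2d$. Written in terms of scalar products, the complexes do not depend on $n\ge2d$ or on the signature. This gives (2).
\end{proof}

\section{Global conformal invariants}\label{globalsec}

From now on $n$ is even. We first show that the invariants \eqref{basis} restrict to a basis of $\cE_n$, and then we bound the dimension of $\cG_n$ from above.

\subsection{Restriction to Einstein metrics}
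An Einstein metric $g$ on $M$ has the ambient metric
\[
\tilde g=2\,\mathrm dx^+\mathrm dx^-+\tau^2g,\qquad\tau=x^++\lambda x^-,
\]
in which $M$ is the submanifold $x^+=1$, $x^-=0$ \cite[Chapter 7]{FG}. The next lemma is a variant of \cite[Section 3]{CKLTY}.

\begin{lemma}\label{ambientlemma}
Let $I$ have even weight $k$, with $4\le k\le n$.
\begin{enumerate}
\item For Ricci-flat metrics, $\widetilde I=I$.
\item For Einstein metrics, $(\Delta^{(n-k)/2}I)^\sim$ equals $c_k\lambda^{(n-k)/2}\widetilde I$ plus a divergence, with a constant $c_k\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\lambda=0$, then $\mathrm d\tau$ is parallel and the ambient curvature is $\tau^2R$. For $1$-forms $\sigma$ on $M$ we have $\widetilde\nabla\sigma=\nabla\sigma-\tau^{-1}(\mathrm d\tau\otimes\sigma+\sigma\otimes\mathrm d\tau)$. So $\widetilde\nabla^j\widetilde R-\tau^2\nabla^jR$ is a sum of products of forms on $M$ with at least one factor $\mathrm d\tau$. As $\mathrm d\tau$ is null and orthogonal to the forms on $M$, these terms drop out of complete contractions. This proves (1).

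For any $\lambda$, the translations of the $(x^+,x^-)$-plane that preserve $\tau$ are isometries of $\tilde g$, and the dilations of this plane are homotheties. Hence $I(\tilde g)=\tau^{-k}\widetilde I$. Since $|\mathrm d\tau|^2=2\lambda$, every function $f$ on $M$ satisfies
\[
\widetilde\Delta(\tau^{-j}f)=\tau^{-j-2}\big(\Delta f+2\lambda\, j(j+1-n)f\big).
\]
The factor $j(j+1-n)$ is nonzero for even $j>0$, and (2) follows by iteration.
\end{proof}

\begin{proposition}\label{lowerprop}
The invariants \eqref{basis} restrict to a basis of $\cE_n$.
\end{proposition}

\begin{proof}
On Einstein metrics $\lambda$ is a natural scalar of weight two, and each element of $\langle\Ric\rangle$ is $\lambda$ times a natural tensor. By Proposition~\ref{ricprop}, a natural scalar of weight $k\ge2$ is therefore, on Einstein metrics, the sum of a combination of the $I_{k,i}$, a divergence, and $\lambda$ times a natural scalar of weight $k-2$. Iterating gives $\dim\cE_n\le1+a_4+\dots+a_n$. It remains to prove linear independence.

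Suppose that a linear combination of the invariants \eqref{basis} equals a divergence on Einstein metrics. For nonzero constant curvature, the divergence and the ambient invariants vanish while $\Pf$ does not. So $\Pf$ does not occur. By Lemma~\ref{ambientlemma}(2) we obtain, for $m=n$, an identity
\begin{equation}\label{relation}
\sum_{k\le m}\lambda^{(m-k)/2}\,\widetilde I_k=\div X_m\qquad\text{for all Einstein metrics.}
\end{equation}
Here $I_k$ is a linear combination of the $I_{k,i}$, and $X_m$ is a natural vector field of weight $m-1$. We have to show that all $I_k$ are zero.

Assume \eqref{relation} for some even $m\ge 4$. For Ricci-flat metrics it reads $I_m=\div X_m$. So $I_m=0$, by the choice of the $I_{m,i}$, and $X_m$ is divergence-free for Ricci-flat metrics. We use Corollary~\ref{divcor}(1) to subtract from $X_m$ a field $\nabla_bZ^{ab}$, which is divergence-free for every metric. After this, $X_m=\lambda X_{m-2}$ on Einstein metrics, with $X_{m-2}$ natural.

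Dividing by $\lambda$ gives \eqref{relation} with $m-2$ in place of $m$ whenever $\lambda\ne0$. By Theorem~\ref{classical}(1) and continuity it also holds for $\lambda=0$. The claim follows by descending induction.
\end{proof}

\subsection{The upper bound}
Let $\cG^d\subset\cG_n$ consist of the classes of those $I$ for which $E=E(I)$ has degree at least $d-1$. Then $\cG^2=\cG_n$. If $I$ represents a class in $\cG^{n/2+1}$, then $E$ involves no derivatives of the curvature. It is divergence-free of weight $n$, so it vanishes by Theorem~\ref{classical}(3). By Theorem~\ref{classical}(2),
\begin{equation}\label{top}
\dim\cG^{n/2+1}\le1 .
\end{equation}

Now let $2\le d\le n/2$, and let $I$ represent a class in $\cG^d$. We regard symbols as differential operators with constant coefficients. For compactly supported symmetric $2$-tensors $k_i$ on $\rr^n$, put
\[
\Phi(k_1,\dots,k_d)=\int_{\rr^n}\big\langle E_{d-1}(k_1,\dots,k_{d-1}),k_d\big\rangle .
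\]
Up to a nonzero factor, this is the $d$-th derivative of $\int I\,\mathrm{dvol}$ at $\eta$. Hence $\Phi$ is symmetric, and it vanishes exactly when the class lies in $\cG^{d+1}$. Since $E$ is divergence-free and trace-free, $\Phi$ vanishes when an argument is $\mathcal L_\xi\eta+f\eta$ with $\xi$ and $f$ compactly supported. Since $E$ is natural and conformally covariant, $\Phi$ is invariant under every $\kappa_b$.

We can write $\Phi=\int T(k_1,\dots,k_d)$, where $T\in\sS$ is quadratic in each $e_i$ and has degree $n$ in the $p_i$. By Fourier transformation, the integral of an element of $\cD^{\otimes d}$ is identically zero if and only if that element vanishes on $\{P=0\}$. So $T$ is unique modulo $\fp$.

\begin{lemma}\label{vertexlemma}
For any such $T$:
\begin{enumerate}
\item $G_iT\in\fp$ for all $i$;
\item if $T\in\fp+(t,u)$, then $\Phi=0$;
\item $K_bT$ vanishes on $\{P=0\}$ for all $b$.
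\end{enumerate}
\end{lemma}

\begin{proof}
For fixed $p_i$ with $P=0$, regard $T$ as a multilinear form on $S^2\V$. It vanishes when the $i$-th argument is $\eta$ or $p_i\otimes v+v\otimes p_i$. This gives (1). Part (2) follows from Lemma~\ref{conelemma}(3), applied on the dense subset of $\{P=0\}$ where all $s_i\ne0$.

Part (3) follows by integrating the identity
\[
\sum_iT(k_1,\dots,\kappa_bk_i,\dots,k_d)=\div\big(T(k_1,\dots,k_d)\,\xi_b\big)+(K_bT)(k_1,\dots,k_d).
\]
To verify it at a point $x_0$, write $\xi_b$ as the sum of its translate centred at $x_0$ and an infinitesimal similarity. The translate vanishes to second order at $x_0$, and it contributes $K_bT$ by definition. The similarity contributes the divergence, because $T$ has constant coefficients, is $\On$-invariant, and contains exactly $n$ derivatives.
\end{proof}

\begin{proposition}\label{upperprop}
For $2\le d\le n/2$ we have $\dim\cG^d/\cG^{d+1}\le h_d$.
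\end{proposition}

\begin{proof}
By Lemma~\ref{vertexlemma}(2), it suffices to bound the dimension of the space of classes of $T$ modulo $\fp+(t,u)$. For $d=2$ such a class is a multiple of $s_1^{n/2}(e_1\cdot e_2)^2$, and $h_2=1$.

Let $d\ge3$. By the proof of Lemma~\ref{koszullemma}, the linear forms $s_i$, $t_i$, $u_i$, $P\cdot p_i$, $P\cdot e_i$ in the scalar products are independent. Complete them to a basis by a set $w$ of scalar products, so that $\C[w]\cong\sQ$. We may choose $T$ to be a polynomial in $s,t,u,w$. Suppose that $\Phi\ne0$, write
\[
T\equiv\sum_\alpha s^\alpha f_\alpha(w)\quad\text{modulo }(t,u),
\]
and let $m$ be the least $|\alpha|$ with $f_\alpha\ne0$. Since $f_\alpha$ has degree $n-2|\alpha|$ in the $p_i$, we have $m\le n/2$.

As $K_bT$ is invariant and linear in $b$, there are unique $L_i,L_i'\in\sS$ with
\[
K_bT=\sum_i(b\cdot p_i)L_i+\sum_i(b\cdot e_i)L_i' .
\]
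At a generic point of $\{P=0\}$, the only linear relation between the $2d$ vectors is $P=0$. So Lemma~\ref{vertexlemma}(3) gives $L_i\equiv L_j$ modulo $\fp$. By Lemma~\ref{wardlemma},
\[
L_i\equiv\sum_{|\alpha|=m}c(\alpha_i)\,s^{\alpha-1_i}f_\alpha\quad\text{modulo }(s)^m+(t,u).
\]
Comparing coefficients, we find
\begin{equation}\label{recursion}
c(\beta_i+1)\,f_{\beta+1_i}=c(\beta_j+1)\,f_{\beta+1_j}\qquad\text{for }|\beta|=m-1 .
\end{equation}
The derivation $G_i$ annihilates all $s_j$ and preserves the ideal $\fp+(t,u)+(s_i)$. Reducing Lemma~\ref{vertexlemma}(1) modulo this ideal and taking the terms of order $m$ in $s$ gives
\begin{equation}\label{gauge}
G_if_\alpha=0\ \text{ in }\sQ\qquad\text{if }|\alpha|=m\text{ and }\alpha_i=0 .
\end{equation}

Suppose first that $m=n/2$. Then the $f_\alpha$ depend only on the products $e_i\cdot e_j$. For fixed $i$, the elements $G_i(e_i\cdot e_j)=p_i\cdot e_j$ with $j\ne i$ are further independent variables in $\sQ$. So if $\alpha_i=0$, then \eqref{gauge} shows that $f_\alpha$ does not depend on $e_i$, and hence $f_\alpha=0$. If all $\alpha_i$ are positive, we use \eqref{recursion} to move $\alpha_1$ to the second entry, one unit at a time. All entries stay below $n/2$ because $\alpha_3\ge1$, so again $f_\alpha=0$. This contradicts the choice of $m$.

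Thus $m<n/2$, and the numbers $c(1),\dots,c(m)$ are negative. By \eqref{recursion} there is a single $f\in\sQ$ with
\begin{equation}\label{leading}
f_\alpha=f\cdot\prod_{i=1}^d\ \prod_{j=1}^{\alpha_i}|c(j)|^{-1}\qquad\text{for all }|\alpha|=m .
\end{equation}
It is symmetric because $\Phi$ is, and it is annihilated by all $G_i$ by \eqref{gauge}. So $f$ is an element of $\Amp_d$ of degree $n-2m$. Filtering the space of classes of $T$ by $m$, we see that its dimension is at most $\dim\Amp_d$. For $d\ge4$, Proposition~\ref{homprop} completes the proof.

For $d=3$ we take for $w$ the variables \eqref{xy}. On $\sQ$ we have $G_1=y_3\partial_{x_2}-y_2\partial_{x_3}$, and cyclically. So $f$ is a polynomial in $\mu=\sum x_iy_i$ with coefficients that are rational in $y$. Being a polynomial that is quadratic in each $e_i$, it is a multiple of $\mu^2$, $\mu\nu$ or $\nu^2$, where $\nu=y_1y_2y_3$. These have degrees $2$, $4$ and $6$. Since $h_3\ge2$, it suffices to exclude $f=\mu^2$.

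Use $p_1$ and $p_3$ as coordinates on $\{P=0\}$. The part of the equation $G_3T=0$ that is linear in $p_3$ says that $T|_{p_3=0}$ does not depend on $e_3$. Hence $T|_{p_3=0}=0$. On $\{P=0,\ p_3=0,\ t=u=0\}$ we have $s_1=s_2$ and $s_3=y_1=y_2=0$, while $s_1$, $y_3$ and the $x_i$ remain independent. If $f=\mu^2$, then by \eqref{leading} the restriction of $T$ to this set is
\[
\gamma\,s_1^{n/2-1}x_3^2y_3^2+\gamma'\,s_1^{n/2}x_1x_2x_3 ,
\]
where $\gamma'$ is a constant and $\gamma$ is a nonempty sum of positive numbers. This is not zero, a contradiction.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{globaltheo}}]
By \eqref{top}, Proposition~\ref{upperprop} and Corollary~\ref{divcor}(2),
\[
\dim\cG_n\le1+h_2+\dots+h_{n/2}=1+a_4+\dots+a_n .
\]
The right-hand side is the number of invariants in \eqref{basis}. They are global conformal invariants, and by Proposition~\ref{lowerprop} they restrict to a basis of $\cE_n$. Hence they form a basis of $\cG_n$, and the restriction map is an isomorphism.
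\end{proof}

\begin{remark}
All the inequalities used in the proof must be equalities. So $h_3=2$, and for $n\ge6$,
\[
\dim\cG_n=4+\sum_{d=4}^{n/2}\dim\Amp_d .
\]
It also follows that $a_4=1$ and $a_6=2$, and that $a_8$ is the number of independent quartic contractions of the Weyl tensor, which is $7$ \cite{BE}. These are the values quoted in the introduction.
\end{remark}

\end{document}
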